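\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pk}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\1}{{\bf 1}}
\newcommand{\w}{\wedge}
\newcommand{\MA}{\mathrm{MA}}
\def\ep{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{preremark}[thm]{Remark}
\newtheorem{preex}[thm]{Example}
\newenvironment{remark}{\begin{preremark}}{\qed\end{preremark}}
\newenvironment{ex}{\begin{preex}}{\qed\end{preex}}

\numberwithin{equation}{section}

\begin{document}

\title[The Monge-Amp\`ere equation for vanishing mass]
{On the Monge-Amp\`ere equation \\ for quasi-plurisubharmonic functions \\
of vanishing mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

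\begin{abstract}
We prove a Calabi-Yau theorem for closed positive $(1,1)$-currents with
arbitrary prescribed singularities in an arbitrary pseudoeffective class on a
compact K\"ahler manifold. The Monge-Amp\`ere mass is allowed to vanish. It
follows that collapsing Calabi-Yau metrics converge for every nef class on a
surface, and in any dimension for classes with bounded potentials. We also
prove a conjecture of Darvas, Di Nezza, and Lu on envelopes of singularity
types.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$ and
let $\theta$ be a smooth closed real $(1,1)$-form. A quasi-plurisubharmonic
(quasi-psh) function $u$ is called {\it $\theta$-psh} if
$\theta_u:=\theta+dd^cu\geq 0$, and it is {\it more singular} than $v$ if
$u\leq v+O(1)$. The non-pluripolar powers $\langle\theta_u^j\rangle$ are closed
positive currents, \cite{BEGZ}, and we denote their masses by
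$$
m_j(u):=\int_X\langle\theta_u^j\rangle\w\omega^{n-j},\qquad j=0,\dots,n.
$$
When $\theta=\omega$ and $u$ has analytic singularities, Andersson, B\l ocki,
and Wulcan, \cite{ABW}, showed that $m_{j-1}(u)-m_j(u)$ is the mass of a
Monge-Amp\`ere current $M^u_j$ carried by the singular set; see \cite{AWW} for
an extension to a larger class of $u$. For general $u$ the masses do not
increase when $u$ is made more singular, \cite{WN, DDL1}. It may well happen
that all mass is lost, so that $m_n(u)=0$. If the class of $\theta$ is not big,
this happens for every $u$.

Yau's solution of the Monge-Amp\`ere equation, \cite{Y}, was extended to big
classes in \cite{BEGZ} and to prescribed singularities by Darvas, Di Nezza, and
Lu, \cite{DDL1, DDL2}. Given a $\theta$-psh function $\rho$, let
$$
P[\rho]:=\big(\sup\{u\ \theta\text{-psh}:\ u\leq 0,\ u\leq\rho+O(1)\}\big)^*,
\qquad \E(\rho):=\{u:\ P[u]=P[\rho]\}.
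$$
Their theorem says that if $m_n(\rho)>0$, then every non-pluripolar measure of
mass $m_n(\rho)$ equals $\langle\theta_u^n\rangle$ for some $u\in\E(\rho)$,
unique up to a constant. See \cite{DDL4, X2} for accounts of this theory.

The purpose of this paper is to remove the assumption $m_n(\rho)>0$. The next
example shows that the operator must then be changed.

\begin{ex}\label{pencil}
Let $\theta=\omega$ be the Fubini-Study form on $\Pk^2$ and let
$\rho=\log\big((|z_1|^2+|z_2|^2)/|z|^2\big)$. The $\omega$-psh functions
$u=\rho+O(1)$ are those of the form $\rho+v\circ\pi$, where $\pi=[z_1:z_2]$ and
$v$ is bounded and $\omega$-psh on $\Pk^1$. For all of them
$\langle\omega_u^2\rangle=0$, and the Monge-Amp\`ere measure of \cite{ABW} is
the point mass at $[1:0:0]$. On the other hand, $v$ is determined up to a
constant by the values of $\omega_u\w\omega$ on unions of fibers of $\pi$.
\end{ex}

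We call the largest $k$ such that $m_k(u)>0$ the {\it rank} of $u$. It does not
depend on $\omega$. With this $k$ we define the probability measure
\begin{equation}\label{def}
\MA(u):=\frac{1}{m_k(u)}\,\langle\theta_u^k\rangle\w\omega^{n-k}.
\end{equation}
In general there is no map like $\pi$, cf.\ Example~\ref{torus}. As a
substitute we use the $\sigma$-algebra $\I(\rho)$ generated by the pluripolar
Borel sets and the sets $\{u<v\}$, where $u,v\in\E(\rho)$.

For $\ep>0$ the function $\rho$ has positive mass $V_\ep$ with respect to
$\theta+\ep\omega$. Let $\E_\ep(\rho)$ be the class $\E(\rho)$ defined by this
form. If $\mu$ is a non-pluripolar probability measure and $\lambda\in\{0,1\}$,
then by \cite{DDL2} there is a unique solution to
\begin{equation}\label{approx}
\big\langle(\theta+\ep\omega+dd^cu_\ep)^n\big\rangle
=V_\ep\,e^{\lambda u_\ep}\mu,\qquad u_\ep\in\E_\ep(\rho).
\end{equation}
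When $\lambda=0$ we normalize solutions so that their supremum is $0$. Our main
result is the following.

\begin{thm}\label{main}
Let $\rho$ be any $\theta$-psh function, let $\mu$ be a non-pluripolar
probability measure, and let $\lambda\in\{0,1\}$.
\begin{itemize}
\item[(i)] There is a unique $u\in\E(\rho)$ such that
\begin{equation}\label{eqn}
\MA(u)=e^{\lambda u}\mu\quad\text{on the $\sigma$-algebra }\I(\rho).
\end{equation}
\item[(ii)] The solution $u$ does not depend on the K\"ahler form $\omega$.
\item[(iii)] The solutions $u_\ep$ to \eqref{approx} tend to $u$ in $L^1(X)$ as
$\ep\to0$.
\item[(iv)] If $\mu$ has a density in $L^p$ for some $p>1$, then $u-P[\rho]$ is
bounded.
\end{itemize}
\end{thm}

Thus $\MA$ is a bijection from $\E(\rho)/\R$ onto the set of restrictions to
$\I(\rho)$ of non-pluripolar probability measures. In particular, {\it a closed
positive $(1,1)$-current is determined by its cohomology class, its singularity
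type, and its last nonvanishing non-pluripolar power}. For rank $n$ this is
Calabi's uniqueness theorem in the form reached in \cite{B, Di, BEGZ, DDL2}.

Part (iii) applies to collapsing K\"ahler metrics.

\begin{cor}\label{collapse}
Let $\alpha$ be a nef $(1,1)$-class and $\mu$ a smooth volume form of mass $1$.
Let $\omega_\ep$ be the K\"ahler form in $\alpha+\ep\{\omega\}$ such that
$\omega_\ep^n$ is a constant multiple of $\mu$. Assume that one of the
following holds:
\begin{itemize}
\item[(a)] $\alpha$ contains a closed positive current with bounded potentials;
\item[(b)] $\alpha^2=0$;
\item[(c)] $n=2$.
\end{itemize}
Then, as $\ep\to0$, $\omega_\ep$ converges weakly to a current with minimal
singularities in $\alpha$ that depends only on $\alpha$ and $\mu$.
\end{cor}

On a Calabi-Yau manifold one can choose $\mu$ so that the $\omega_\ep$ are
Ricci-flat. The problem of their convergence is discussed by Tosatti,
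\cite{T2}, for K3 surfaces, and (c) settles weak convergence in that case.
Convergence was known when $\alpha$ is big, \cite{BEGZ}, and when $\alpha$ is
the pullback of a K\"ahler class under a fibration, \cite{T1}, cf.\ \cite{ST}.
It is automatic when $\alpha$ contains only one closed positive current, as in
\cite{SSV}.

We also characterize equality in the monotonicity theorem. Only one of the
masses has to be checked.

\begin{thm}\label{equal}
Let $u$ and $v$ be $\theta$-psh with $u\leq v+O(1)$, and let $k$ be the rank of
$v$. The following are equivalent:
\begin{itemize}
\item[(i)] $m_k(u)=m_k(v)$;
\item[(ii)] for each $t\in(0,1)$ there is a $\theta$-psh $h$ such that
$(1-t)v+th\leq u$;
\item[(iii)] $P[u]=P[v]$;
\item[(iv)] $m_j(u)=m_j(v)$ for all $j$.
\end{itemize}
Moreover, $P[P[u]]=P[u]$ for every $\theta$-psh $u$.
\end{thm}

For $k=n$ this is in \cite{DDL1, DDL3}. The implication (iv)$\Rightarrow$(iii)
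for vanishing mass was conjectured in \cite[Section~2]{DDL3}, cf.\
Remark~\ref{ceiling}.

The proofs rest on estimates for $\theta+\ep\omega$ that survive division by
$V_\ep$. Several tools come from the case of positive mass. The envelopes of
$Au-(A-1)v$ are taken from \cite{DDL3}, and the use of envelopes for uniform
bounds is in the spirit of \cite{GL}. The uniqueness proof combines the
Cauchy-Schwarz inequality, as in \cite{B}, with an auxiliary equation and the
mixed Monge-Amp\`ere inequality, as in \cite{Di}. For the independence of
$\omega$ we adapt Popovici's proof, \cite{P}, of the reverse
Khovanskii-Teissier inequality, cf.\ \cite{LX}.

In Section~\ref{pos} we recall what we need about positive mass and prove a
continuity estimate. Theorem~\ref{equal} and a domination principle are proved
in Section~\ref{dom}. Section~\ref{uni} deals with uniqueness and
Section~\ref{ind} with the dependence on $\omega$. We prove Theorem~\ref{main}
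and Corollary~\ref{collapse} in Section~\ref{pf}, and Section~\ref{last}
contains some comments.

\section{The case of positive mass}\label{pos}

From now on all products of currents are non-pluripolar and we omit the
brackets. We let $dd^c=(i/2\pi)\partial\bar\partial$. Differences of quasi-psh
functions are defined outside a pluripolar set, which none of our measures
charges. The letter $R$ stands for a product of $n-1$ closed positive
$(1,1)$-currents.

Let $0<\ep\leq1$. If $a$ is $(\theta+\ep\omega)$-psh we write
$T_a=\theta+\ep\omega+dd^ca$, and $\MA_\ep(a)=T_a^n/\int T_a^n$ provided that
the mass is positive. If $u$ is $\theta$-psh, then
\begin{equation}\label{expand}
T_u^n=\sum_{j=0}^n\binom nj\ep^{n-j}\,\theta_u^j\w\omega^{n-j}.
\end{equation}
Therefore
\begin{equation}\label{tv}
\MA_\ep(u)\longrightarrow\MA(u)\quad\text{in total variation as }\ep\to0.
\end{equation}

We will use the following known results.

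\smallskip
(A) Non-pluripolar products are symmetric, multilinear, and local in the
plurifine topology. If $S_1,\dots,S_n$ are closed positive $(1,1)$-currents on
an open set and $S_i^n\geq f_i\sigma$ for a positive measure $\sigma$, then
$S_1\w\dots\w S_n\geq(f_1\cdots f_n)^{1/n}\sigma$. See \cite[Section~1]{BEGZ}.

\smallskip
(B) The mass $\int_X S_1\w\dots\w S_n$ does not increase if the factors are
replaced by more singular cohomologous ones, \cite[Theorem~1.1]{DDL1}.

\smallskip
(C) If $f$ and $g$ are bounded differences of quasi-psh functions, then
$\int f\,dd^cg\w R=\int g\,dd^cf\w R$, \cite{X1, Lu}. Here $dd^cg\w R$ is
defined by multilinearity.

\smallskip
(D) Let $a\leq b$ be $(\theta+\ep\omega)$-psh. Then $T_a^n\leq T_b^n$ on
$\{a=b\}$. If $A>1$ and $\int T_a^n>(1-A^{-n})\int T_b^n$, then there is a
largest $(\theta+\ep\omega)$-psh function $h=h_A$ such that $h+(A-1)b\leq Aa$,
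and
\begin{equation}\label{contact}
T_h^n\leq A^n\,\1_{\{h+(A-1)b=Aa\}}\,T_a^n.
\end{equation}
See \cite[Section~4]{DDL3}. Notice that $h_A\leq a$. If the hypothesis also
holds for some $B>A$, then $h_A\geq(A/B)h_B+(1-A/B)b$, so by (B),
\begin{equation}\label{hmass}
\int T_h^n\geq(1-A/B)^n\int T_b^n.
\end{equation}

\smallskip
(E) Let $\phi_\ep$ be the envelope $P[\rho]$ with respect to
$\theta+\ep\omega$. Then $\phi_\ep\in\E_\ep(\rho)$, and $\E_\ep(\rho)$ consists
of all $(\theta+\ep\omega)$-psh $a\leq\phi_\ep+O(1)$ with $\int T_a^n=V_\ep$.
Equation \eqref{approx} is uniquely solvable. See \cite{DDL1, DDL2, DDL4}.

\smallskip
(F) Let $\sigma$ be a finite non-pluripolar measure. A sequence of
$(\theta+\omega)$-psh functions that converges in $L^1(X)$ converges in
$\sigma$-measure to its $(\theta+\omega)$-psh limit. This follows from
\cite[Lemma~11.5]{GZ} by truncation. By compactness, $\sigma(a\leq-L)\to0$ as
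$L\to\infty$, uniformly over all $(\theta+\omega)$-psh $a$ with $\sup a=0$.

\smallskip
For $t>0$ we write $[x]_t=\max(-t,\min(x,t))$. Then
\begin{equation}\label{trunc}
[a-b]_t=a'-b',\qquad a'=\max(a,b-t),\quad b'=\max(b,a-t).
\end{equation}

\begin{lma}\label{basic}
The class $\E_\ep(\rho)$ is convex and closed under maxima. If
$a,b\in\E_\ep(\rho)$, then
\begin{equation}\label{comp}
\int T_a\w R=\int T_b\w R,\qquad
\int_{\{a<b\}}T_b\w R\leq\int_{\{a<b\}}T_a\w R.
\end{equation}
If moreover $g$ is a bounded difference of quasi-psh functions, then
\begin{equation}\label{parts}
\Big|\int g\,(T_a-T_b)\w R-\int[a-b]_t\,dd^cg\w R\Big|
\leq2\sup|g|\int_{\{|a-b|\geq t\}}(T_a+T_b)\w R.
\end{equation}
\end{lma}

\begin{proof}
By (D) and (E), for each $A>1$ there is an $h$ such that
$(1-1/A)\phi_\ep+h/A\leq a-\sup a\leq\phi_\ep$. Hence (B) gives
$\int T_a\w R=\int T_{\phi_\ep}\w R$. This proves the equality in \eqref{comp}
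and, by multilinearity, the convexity. Maxima are in $\E_\ep(\rho)$ by (B). By
plurifine locality,
$$
\int T_a\w R=\int T_{\max(a,b)}\w R
\geq\int_{\{a<b\}}T_b\w R+\int_{\{a>b\}}T_a\w R.
$$
Replacing $b$ by $b-\delta$ and letting $\delta\to0$ we get the inequality in
\eqref{comp}. With the notation \eqref{trunc}, the measures $T_{a'}\w R$ and
$T_a\w R$ have the same mass and agree on $\{|a-b|<t\}$. The same holds for
$b'$ and $b$. Thus \eqref{parts} follows from (C).
\end{proof}

Repeated use of \eqref{comp} gives
\begin{equation}\label{mixed}
\int_{\{a<b\}}T_b^n\leq\int_{\{a<b\}}T_a^j\w T_b^{n-j}
\leq\int_{\{a<b\}}T_a^n,\qquad 0\leq j\leq n.
\end{equation}
The point of the next estimate is that the constants do not involve $\ep$.

\begin{prop}\label{cont}
Let $a,b,p,q\in\E_\ep(\rho)$ and assume that $g=p-q$ is bounded. Then for all
$t>0$,
$$
\Big|\int g\,\big(\MA_\ep(a)-\MA_\ep(b)\big)\Big|\leq 2nt+
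4n\sup|g|\int_{\{|a-b|>t/2\}}\big(\MA_\ep(a)+\MA_\ep(b)\big).
$$
\end{prop}

\begin{proof}
Apply \eqref{parts} to $R=T_a^j\w T_b^{n-1-j}$ and sum over $j$. Since
$dd^cg=T_p-T_q$, the second integral in \eqref{parts} is at most $2tV_\ep$ in
absolute value. The right hand side is estimated by \eqref{mixed} on
$\{a<b-t/2\}$ and on $\{b<a-t/2\}$.
\end{proof}

\section{Proof of Theorem~\ref{equal} and a domination principle}\label{dom}

We first show that the envelopes in (D) do not degenerate as $\ep\to0$.

\begin{lma}\label{env}
Let $u\leq v$ be $\theta$-psh and assume that $m_k(u)=m_k(v)$, where $k$ is the
rank of $v$. For each $A>1$ there is a $\theta$-psh function $h$ such that
$h+(A-1)v\leq Au$ and
\begin{equation}\label{key}
A^n\,\MA(u)\big(D\cap\{u<v\}\big)+\MA(u)\big(D\cap\{u=v\}\big)\geq1,
\end{equation}
where $D=\{u>-\infty,\ h+(A-1)v=Au\}$.
\end{lma}

\begin{proof}
By (B), $u$ has rank $k$. It follows from \eqref{expand} that
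$\int T_u^n/\int T_v^n\to1$ as $\ep\to0$. For small $\ep$ we thus get from (D)
a largest $(\theta+\ep\omega)$-psh function $h_\ep$ with
$h_\ep+(A-1)v\leq Au$. Any fixed $B$ is allowed in \eqref{hmass} when $\ep$ is
small, so $\int T_{h_\ep}^n/\int T_u^n\to1$.

Define $D_\ep$ as $D$, with $h_\ep$ in place of $h$. We have $h_\ep\leq u$,
with equality on $D_\ep\cap\{u=v\}$, and so $T_{h_\ep}^n\leq T_u^n$ on this
set. Together with \eqref{contact} this yields
$$
A^n\,\MA_\ep(u)\big(D_\ep\cap\{u<v\}\big)
+\MA_\ep(u)\big(D_\ep\cap\{u=v\}\big)\geq1-o(1).
$$
By \eqref{tv} we may replace $\MA_\ep(u)$ by $\MA(u)$. As $\ep$ decreases to
$0$, $h_\ep$ decreases to a function $h$ and $D_\ep$ decreases to $D$. Hence
\eqref{key} holds. In particular $D$ is nonempty, so $h\not\equiv-\infty$, and
therefore $h$ is $\theta$-psh.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equal}]
We may assume that $u\leq v$. Lemma~\ref{env} with $A=1/t$ shows that (i)
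implies (ii).

Assume (ii), and let $w\leq0$ be $\theta$-psh and more singular than $v$. Then
$(1-t)w+t(h-\sup h)$ is nonpositive and more singular than $u$, so it is at
most $P[u]$. The functions $h-\sup h$ are bounded in $L^1(X)$, and letting
$t\to0$ we get $w\leq P[u]$. Thus $P[v]\leq P[u]$. The reverse inequality is
clear, so (iii) holds.

Next, for any $\theta$-psh $\rho$, the functions $\phi_\ep$ in (E) decrease to
a $\theta$-psh function $\phi_0$, and
$$
\rho-\sup\rho\leq P[\rho]\leq\phi_0\leq\phi_\ep.
$$
By (B) and (E), these four functions have the same mass with respect to
$\theta+\ep\omega$. Comparing coefficients in \eqref{expand} we find that
\begin{equation}\label{same}
m_j(\rho)=m_j(P[\rho])=m_j(\phi_0),\qquad j=0,\dots,n.
\end{equation}
Hence (iii) implies (iv), which implies (i). The last statement follows from
\eqref{same} and (iv)$\Rightarrow$(iii).
\end{proof}

In the same way \eqref{same} gives $\phi_0\leq P[\phi_0]=P[\rho]$, and so
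\begin{equation}\label{decr}
\phi_\ep\searrow P[\rho]\quad\text{as }\ep\searrow0.
\end{equation}

\begin{remark}\label{ceiling}
The conjecture in \cite{DDL3} says that $P[u]$ is the largest $\theta$-psh
$v\leq0$ that is less singular than $u$ and has the same masses
$\int\theta_v^j\w\theta_V^{n-j}$ as $u$. Here the class of $\theta$ is big and
$V$ has minimal singularities. If these masses agree, then $(u+V)/2$ and
$(v+V)/2$ have the same positive mass. By (ii) and (B) we get
$\int\theta_u\w R=\int\theta_v\w R$ for all $R$, which gives (iv). Conversely,
(ii) and (B) imply that all mixed masses of $u$ and $v$ agree. Thus the
conjecture follows from Theorem~\ref{equal}.
\end{remark}

From now on we fix $\rho$, let $k$ be its rank, and write $\E$, $\E_\ep$, and
$\I$ for $\E(\rho)$, $\E_\ep(\rho)$, and $\I(\rho)$. By Theorem~\ref{equal},
$\E$ consists of all $\theta$-psh $u\leq P[\rho]+O(1)$ with the same masses as
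$\rho$. Hence $\E\subset\E_\ep$, and by Lemma~\ref{basic}, $\E$ is convex and
closed under maxima.

It follows that the bounded Borel functions that are equal to $c(p-q)$ outside
a pluripolar set, for some $c\geq0$ and $p,q\in\E$, form a vector lattice
containing the constants. By \eqref{trunc} it generates $\I$. The monotone
class theorem now shows that two finite non-pluripolar measures $\sigma$ and
$\sigma'$ agree on $\I$ if and only if
\begin{equation}\label{test}
\int(p-q)\,d\sigma=\int(p-q)\,d\sigma'\quad
\text{whenever $p,q\in\E$ and $p-q$ is bounded}.
\end{equation}

\begin{prop}\label{domination}
If $u,v\in\E$ and $v\leq u$ almost everywhere with respect to $\MA(u)$, then
$v\leq u$ on $X$.
\end{prop}

\begin{proof}
Replacing $v$ by $\max(u,v)$ we may assume that $u\leq v$ and $\MA(u)(u<v)=0$.
Let $h_A$ be the function in Lemma~\ref{env}. By \eqref{key}, $h_A=u$ almost
everywhere with respect to $\MA(u)$. Thus $\sup h_A$ is bounded below
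independently of $A$, and hence so is $\int h_A\,\omega^n$. Since
$h_A\leq u-(A-1)(v-u)$, we conclude that $\int(v-u)\,\omega^n=0$. Thus $u=v$.
\end{proof}

\section{Injectivity of the Monge-Amp\`ere operator}\label{uni}

\begin{thm}\label{unique}
If $u,v\in\E$ and $\MA(u)=\MA(v)$ on $\I$, then $u-v$ is constant.
\end{thm}

Fix $u\in\E$ and let $R=T_u^{n-1}/V_\ep$. Then $T_a\w R$ is a probability
measure for each $a\in\E_\ep$. On the vector space of bounded functions
$c(a-b)$, where $a,b\in\E_\ep$, we consider the bilinear form
$$
Q_\ep(f,g)=-\int f\,dd^cg\w R.
$$
It is symmetric by (C).

\begin{lma}\label{flux}
If $a,b\in\E_\ep$ and $f=[a-b]_t$, then
$$
Q_\ep(f,f)=\int_{-t}^t\Big(\int_{\{a<b+r\}}(T_a-T_b)\w R\Big)dr.
$$
In particular $0\leq Q_\ep(f,f)\leq2t$, and $Q_\ep$ is positive semidefinite.
\end{lma}

\begin{proof}
Write $f=a'-b'$ as in \eqref{trunc}. Since $f=t-\int_{-t}^t\1_{\{a<b+r\}}dr$
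and $dd^cf\w R$ has total mass zero, the formula holds with $T_{a'}-T_{b'}$ in
place of $T_a-T_b$. Let $|r|<t$. On $\{a<b+r\}$ we have $T_{b'}\w R=T_b\w R$.
The probability measures $T_{a'}\w R$ and $T_a\w R$ agree on the complement of
this set, and so they give it the same mass. This proves the formula.
Positivity follows from \eqref{comp}. Finally, if $a-b$ is bounded it equals
$[a-b]_t$ for large $t$.
\end{proof}

The next lemma plays the role of a Poincar\'e inequality that is uniform in
$\ep$.

\begin{lma}\label{poincare}
Let $f=c(p-q)$ be bounded, where $p,q\in\E$. If $Q_\ep(f,f)\to0$ as $\ep\to0$,
then $f$ is constant almost everywhere with respect to $\MA(u)$.
\end{lma}

\begin{proof}
We may assume that $0\leq f\leq1$. Let $c_\ep$ be the mean and $s_\ep$ the
variance of $f$ with respect to $\MA_\ep(u)$. Fix $0<\tau<1/2$ and let
$F=1+\tau(f-c_\ep)$. By (E) there is $w=w_\ep\in\E_\ep$ with $\sup w=0$ and
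$T_w^n=F\,T_u^n$. By (A),
$$
T_w\w R\geq F^{1/n}\,\MA_\ep(u).
$$
Since $(1+x)^{1/n}\geq1+x/n-x^2$ for $|x|\leq1/2$, we have
$$
\int fF^{1/n}\,\MA_\ep(u)\geq c_\ep+\tau s_\ep/n-\tau^2.
$$

Let $g=[w-u]_L=w'-u'$ as in \eqref{trunc}, and let $e(\ep,L)$ be the mass of
$\MA_\ep(u)$ on $\{|w-u|\geq L\}$. Outside this set the probability measures
$T_{w'}\w R$ and $T_{u'}\w R$ coincide with $T_w\w R$ and $\MA_\ep(u)$,
respectively. Therefore
$$
\int f\,T_{w'}\w R\geq c_\ep+\frac{\tau s_\ep}n-\tau^2-2e(\ep,L),
\qquad\int f\,T_{u'}\w R\leq c_\ep+e(\ep,L).
$$
We subtract, and use the Cauchy-Schwarz inequality and Lemma~\ref{flux}:
$$
\frac{\tau s_\ep}n-\tau^2-3e(\ep,L)\leq-Q_\ep(f,g)
\leq\big(2L\,Q_\ep(f,f)\big)^{1/2}.
$$
By \eqref{tv} and (F), applied to $\sigma=\MA(u)$, the number
$\limsup_{\ep\to0}e(\ep,L)$ tends to $0$ as $L\to\infty$. Letting first
$\ep\to0$ and then $L\to\infty$, we see that the variance of $f$ with respect
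to $\MA(u)$ is at most $n\tau$. Since $\tau$ is arbitrary, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unique}]
Let $f=[u-v]_t$. By Lemma~\ref{flux} and \eqref{mixed},
$$
Q_\ep(f,f)\leq\int_{-t}^t
\Big(\int_{\{u<v+r\}}\big(\MA_\ep(u)-\MA_\ep(v)\big)\Big)dr.
$$
The sets $\{u<v+r\}$ are in $\I$, so the right hand side tends to $0$ by
\eqref{tv}. Since $t$ is arbitrary, Lemma~\ref{poincare} gives a constant $c$
such that $\{u=v+c\}$ has full measure for $\MA(u)$. This set is in $\I$, so it
has full measure for $\MA(v)$ as well. Two applications of
Proposition~\ref{domination} show that $u=v+c$ on $X$.
\end{proof}

\section{Dependence on the K\"ahler form}\label{ind}

Neither $\E$ nor $\I$ depends on $\omega$, but the measure \eqref{def} does.
Let $\MA'$ be the operator defined by another K\"ahler form $\omega'$, not
necessarily cohomologous to $\omega$. For a fibration the following result
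expresses that almost all fibers have the same volume.

\begin{thm}\label{indep}
If $u\in\E$, then $\MA(u)=\MA'(u)$ on $\I$.
\end{thm}

We may assume that $d:=n-k>0$. Fix a bounded function $H=p-q\geq0$ with
$p,q\in\E$.

\begin{lma}\label{closed}
For all $w\in\E_\ep$ we have
$\int H\,T_w^d\w\theta_u^k=\ep^d\int H\,\omega^d\w\theta_u^k$.
\end{lma}

\begin{proof}
By \eqref{comp}, $\int\theta_p\w\theta_u^k\w\omega^{d-1}=m_{k+1}(u)=0$. Any
closed positive $(1,1)$-current becomes cohomologous to a multiple of $\omega$
after adding a suitable K\"ahler form. Hence, by (B), the product of
$\theta_p\w\theta_u^k$ with any $d-1$ such currents vanishes. The same is true
with $q$ or $u$ in place of $p$.

Thus $dd^cH\w R=0$ for $R=T_w^i\w T_u^{d-1-i}\w\theta_u^k$. Letting
$t\to\infty$ in \eqref{parts} we get $\int H\,(T_w-T_u)\w R=0$. We can
therefore replace the factors $T_w$ by $T_u$ one at a time, and
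$T_u^d\w\theta_u^k=\ep^d\omega^d\w\theta_u^k$.
\end{proof}

\begin{lma}\label{rkt}
We have
\begin{equation}\label{reverse}
\Big(\int T_u^k\w\omega'^d\Big)\Big(\ep^d\int H\,\omega^d\w\theta_u^k\Big)
\geq\binom nk^{-1}V_\ep\int H\,\omega'^d\w\theta_u^k.
\end{equation}
\end{lma}

\begin{proof}
If $\gamma\geq0$ is a $(1,1)$-form and $\Theta$ is a positive $(k,k)$-form at a
point, then
\begin{equation}\label{point}
(\gamma^k\w\omega'^d)(\gamma^d\w\Theta)\geq
\binom nk^{-1}\gamma^n\,(\omega'^d\w\Theta).
\end{equation}
Indeed, we may assume that $\gamma=\sum e_i$ and $\omega'=\sum b_ie_i$, where
$e_i=\sqrt{-1}\,dz_i\w d\bar z_i$. Then \eqref{point} reduces to
$(\sum b_I)(\sum e_I\w\Theta)\geq\sum b_I\,e_I\w\Theta$, with sums over
$|I|=d$. In order to use it we must regularize $\theta_u^k$.

For $x\leq0$ let $\chi_L(x)=\max(1+x/L,0)$. Let $\psi$ be the sum of
$u-\sup u$, $p-\sup p$, and $q-\sup q$, and let $G=H\chi_L(\psi)$. Truncating
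$p$ and $q$ far below does not change $G$, so $G$ is a difference of bounded
quasi-psh functions. Choose a finite partition of unity $\xi_i$ subordinate to
coordinate balls in which $\theta=dd^cg_i$ with $g_i$ bounded. Let
$c_i=\max(g_i+u,-L')$, where $L'$ is so large that $c_i=g_i+u$ on
$\{\psi>-L\}$. Take smooth psh $c_{i,j}$ decreasing to $c_i$ near the support
of $\xi_i$, and put
$$
\Theta_j=\sum_i\xi_i\,(dd^cc_{i,j})^k,\qquad
\Theta=\sum_i\xi_i\,(dd^cc_i)^k,\qquad \mu_j=G\,\omega'^d\w\Theta_j.
$$
By \cite{BT} and plurifine locality, the mass $a_j$ of $\mu_j$ tends to
$a=\int G\,\omega'^d\w\theta_u^k$. Since $G$ increases to $H$ outside a
pluripolar set as $L\to\infty$, it is enough to prove \eqref{reverse} with $a$
in place of the last integral. We may assume that $a>0$.

By (E) there are $w_j\in\E_\ep$ with $\sup w_j=0$ and
$T_{w_j}^n=V_\ep\mu_j/a_j$. Let $\gamma_j$ be the absolutely continuous part of
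$T_{w_j}$. Then $T_{w_j}^m\geq\gamma_j^m$ for all $m$. For bounded potentials
this follows by convolution and Fatou's lemma, and in general by plurifine
locality. Moreover $\gamma_j^n\geq V_\ep\mu_j/a_j$. To see this, apply (A)
locally to $T_{w_j}\w\beta^{n-1}$, take absolutely continuous parts, and let
$\beta$ run through a countable dense set of positive forms with constant
coefficients.

From \eqref{comp}, \eqref{point}, and the Cauchy-Schwarz inequality we now get,
for $N>0$,
\begin{multline}\label{cs}
\Big(\int T_u^k\w\omega'^d\Big)
\Big(\int\chi_N(w_j)\,G\,T_{w_j}^d\w\Theta_j\Big)\\
\geq\binom nk^{-1}\frac{V_\ep}{a_j}\Big(\int\chi_N(w_j)^{1/2}d\mu_j\Big)^2.
\end{multline}
By the Chern-Levine-Nirenberg inequality, $\int|w_j|\,d\mu_j\leq C$ for all
$j$. Hence the last integral in \eqref{cs} is at least $a_j-C/N$.

We claim that for fixed $N$,
\begin{equation}\label{claim}
\int\chi_N(w_j)\,G\,T_{w_j}^d\w(\Theta_j-\Theta)\longrightarrow0,
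\qquad j\to\infty.
\end{equation}
This is trivial if $k=0$. Otherwise, consider the $i$th ball. The function
$G_j=\xi_i\chi_N(w_j)G$ has compact support and is a difference of psh
functions that are bounded uniformly in $j$. Since $G_j=0$ on $\{w_j\leq-N\}$,
we may replace $T_{w_j}$ by $dd^cb_j$, where $b_j$ is a truncated local
potential, also bounded uniformly in $j$. After an integration by parts the
contribution of this ball to \eqref{claim} becomes
$$
\sum_{l=0}^{k-1}\int(c_{i,j}-c_i)\,dd^cG_j\w(dd^cb_j)^d
\w(dd^cc_{i,j})^l\w(dd^cc_i)^{k-1-l}.
$$
The total variations of the measures here are dominated by a fixed multiple of
the Bedford-Taylor capacity. The functions $c_{i,j}-c_i$ are uniformly bounded
and tend to $0$ in capacity, \cite{BT}. This proves \eqref{claim}.

Finally, by plurifine locality and Lemma~\ref{closed},
$$
\int\chi_N(w_j)\,G\,T_{w_j}^d\w\Theta\leq\int H\,T_{w_j}^d\w\theta_u^k
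=\ep^d\int H\,\omega^d\w\theta_u^k.
$$
It remains to let $j\to\infty$ and then $N\to\infty$ in \eqref{cs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{indep}]
Divide \eqref{reverse} by $\ep^d$ and let $\ep\to0$. The first factor tends to
$\int\theta_u^k\w\omega'^d$, and $V_\ep/\ep^d\to\binom nk m_k(u)$ by
\eqref{expand}. The binomial coefficients cancel, and we get
$$
\int H\,\MA(u)\geq\int H\,\MA'(u).
$$
The same holds for $C-H$ when $C$ is a large constant, so we have equality. The
theorem follows from \eqref{test}.
\end{proof}

\section{Proof and discussion of Theorem~\ref{main}}\label{pf}

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with uniqueness. For $\lambda=0$ this is Theorem~\ref{unique}. Let
$\lambda=1$ and let $u$ and $v$ be solutions. By \eqref{mixed} and \eqref{tv},
$$
\int_{\{u<v\}}e^v\,d\mu=\int_{\{u<v\}}\MA(v)\leq\int_{\{u<v\}}\MA(u)
=\int_{\{u<v\}}e^u\,d\mu.
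$$
Hence $\{u<v\}$ is a null set for $\mu$, and thus for $\MA(u)$.
Proposition~\ref{domination} gives $v\leq u$, and by symmetry $u=v$.

\smallskip
Next we consider the solutions $u_\ep$ to \eqref{approx}. Let
$v_\ep=u_\ep-\sup u_\ep$. If $\lambda=1$, then
$e^{-\sup u_\ep}=\int e^{v_\ep}d\mu$, so $\sup u_\ep$ is bounded by (F). Thus,
for both values of $\lambda$, the family $u_\ep$ is relatively compact in
$L^1(X)$ and
\begin{equation}\label{bound}
\MA_\ep(u_\ep)\leq C\mu.
\end{equation}
Let $u$ be the $\theta$-psh limit of $u_\ep$ along some sequence $\ep\to0$. In
view of the uniqueness, (i) and (iii) follow if we show that $u\in\E$ and that
$u$ solves \eqref{eqn}.

Let $\phi=P[\rho]$. Since $v_\ep\leq\phi_\ep$, \eqref{decr} gives
$u\leq\phi+O(1)$. Fix $A>1$ and let $h_\ep$ be the function obtained by
applying (D) to $v_\ep\leq\phi_\ep$. It has mass $V_\ep$ by \eqref{hmass}. On
the contact set in \eqref{contact} we have $Av_\ep\leq h_\ep$, because
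$\phi_\ep\leq0$. Hence, by \eqref{bound},
$$
A^{-n}\leq C\mu\big(Av_\ep\leq\sup h_\ep\big).
$$
By (F), the numbers $\sup h_\ep\leq0$ are bounded below. A subsequence of
$h_\ep$ therefore converges to a $\theta$-psh function $h$, and
$h+(A-1)\phi\leq Au+O(1)$. Since $A$ is arbitrary, Theorem~\ref{equal} shows
that $u\in\E$.

By (F), $u_\ep\to u$ in measure with respect to $\mu+\MA(u)$. Let $g=p-q$ be
bounded, $p,q\in\E$, and apply Proposition~\ref{cont} to $a=u_\ep$ and $b=u$.
The integral on its right hand side tends to $0$ by \eqref{bound} and
\eqref{tv}, and $t$ is arbitrary. Therefore
$$
\int g\,\MA(u)=\lim\int g\,\MA_\ep(u_\ep)=\lim\int g\,e^{\lambda u_\ep}d\mu
=\int g\,e^{\lambda u}d\mu.
$$
By \eqref{test}, $u$ solves \eqref{eqn}. This proves (i) and (iii). Part (ii)
follows from (i) and Theorem~\ref{indep}.

\smallskip
For (iv) we use an iteration of the type in \cite{K}. After absorbing
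$e^{\lambda u}$ into $\mu$ we may assume that $\lambda=0$ and $\sup u=0$, so
that $u\leq\phi$. By Skoda's uniform integrability theorem, see \cite{GZ}, and
H\"older's inequality, there are $C,c>0$ such that
$\mu(h-\sup h\leq-t)\leq Ce^{-ct}$ for all $\theta$-psh $h$. Let
$$
y(s)=\mu(u\leq\phi-s)=\MA(u)(u\leq\phi-s);
$$
the equality holds since the set is in $\I$.

Assume that $y(s)<A^{-n}$, and take $h$ and $D$ from Lemma~\ref{env} with
$v=\phi$. Since $h\leq\phi$ we have $h-\sup h\leq P[\phi]=\phi$. Hence
$A(u-\phi)=h-\phi\leq\sup h$ on $D$. By \eqref{key}, $\MA(u)(D)\geq A^{-n}$,
and so $\sup h>-As$. It follows that $u-\phi\geq h/A\geq-s+(h-\sup h)/A$. We
have shown that
$$
y(s)<A^{-n}\quad\Longrightarrow\quad y(s+t)\leq Ce^{-cAt},\qquad t>0.
$$
Choose $j_0\geq1$ such that $C\exp(-c2^{j/2})<2^{-n(j+1)}$ for $j\geq j_0$, and
$s_0$ such that $y(s_0)<2^{-nj_0}$. Using the implication successively with
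$A=2^j$ and $t=2^{-j/2}$ we find that $y(s)=0$ for
$s=s_0+\sum_{j\geq j_0}2^{-j/2}$. By Proposition~\ref{domination},
$u\geq\phi-s$ on $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{collapse}]
Let $\theta\in\alpha$ and let $\rho$ have minimal singularities. Assume first
that no mass is lost, that is,
\begin{equation}\label{noloss}
m_j(\rho)=\alpha^j\cdot\{\omega\}^{n-j},\qquad j=0,\dots,n.
\end{equation}
Then $V_\ep$ is the volume of the K\"ahler class $\alpha+\ep\{\omega\}$. By
Theorem~\ref{equal}, $\E_\ep$ contains all smooth $(\theta+\ep\omega)$-psh
functions. Hence $\omega_\ep=T_{u_\ep}$, where $u_\ep$ solves \eqref{approx}
with $\lambda=0$, and Theorem~\ref{main} gives the conclusion. Now
\eqref{noloss} holds for every $\omega$ in case (a), by Stokes' theorem. It
also holds if $\alpha$ is nef and big, \cite[Section~1]{BEGZ}. A nef class on a
surface is big unless its square is zero, so only (b) remains.

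Suppose that $\alpha^2=0$. If $\rho$ has rank $0$, then $\MA$ is constant on
$\E$, and so $\E=\rho+\R$ by Theorem~\ref{unique}. For any $\theta$-psh $v$ the
functions $\max(v,\rho-C)$ are in $\E$, and letting $C\to\infty$ we get
$v\in\rho+\R$. Thus $\alpha$ contains only one closed positive current, and
$\omega_\ep$ converges to it by compactness.

Otherwise the class $\beta$ of $S=\langle\theta_\rho\rangle$ is nonzero. Write
$(x,y)=x\cdot y\cdot\{\omega\}^{n-2}$. Both $\beta$ and $\alpha-\beta$ are
pseudoeffective, $\alpha$ is nef, and $(\alpha,\alpha)=0$. Hence
$(\alpha,\beta)=0$. Since $S$ does not charge divisors, by \cite{D} each class
$\beta+\delta\{\omega\}$, $\delta>0$, contains a closed positive current with
analytic singularities in codimension at least $2$. Its square in the sense of
Demailly is positive, and therefore $(\beta,\beta)\geq0$. By the Hodge index
theorem, $\beta=c\alpha$ with $c>0$. Thus $S/c$ is a current in $\alpha$ that
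does not charge pluripolar sets, and (B) gives \eqref{noloss} for $j=1$. Since
$V_\ep\leq(\alpha+\ep\{\omega\})^n$, we then get $m_j(\rho)=0$ for $j\geq2$
from \eqref{expand}. So \eqref{noloss} holds in this case as well.
\end{proof}

\begin{ex}
Let $\pi\colon X\to Y$ be a holomorphic surjection with connected fibers onto a
K\"ahler manifold $(Y,\eta)$ of dimension $k$, and let $\theta=\pi^*\eta$ and
$\rho=0$. The $\theta$-psh functions are the pullbacks of the $\eta$-psh
functions. Up to pluripolar sets, $\I$ consists of the preimages of Borel sets
in $Y$. For $u=v\circ\pi$, \eqref{eqn} means that
$$
(\eta+dd^cv)^k=\Big(\int_Y\eta^k\Big)\,e^{\lambda v}\,\pi_*\mu.
$$
This is the equation on the base that appears in \cite{ST, T1}.
\end{ex}

\begin{ex}\label{torus}
Let $X$ be a complex torus, let $\theta\geq0$ have constant coefficients, and
let $\rho=0$. Let $K\subset X$ be the closure of the image of $\ker\theta$. By
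Liouville's theorem every $\theta$-psh function is invariant under $K$.
Conversely, a small multiple of any smooth $K$-invariant function is
$\theta$-psh. Thus, up to pluripolar sets, $\I$ is the Borel $\sigma$-algebra
of the real torus $X/K$. This torus may have odd dimension.
\end{ex}

\section{Some further comments}\label{last}

Assume that the canonical bundle $K_X$ is pseudoeffective. Let $\mu$ be a
smooth volume form of mass $1$, let $\theta=dd^c\log\mu\in c_1(K_X)$, and let
$\rho$ have minimal singularities. Theorem~\ref{main} with $\lambda=1$ gives a
current $\theta_u$ with minimal singularities. Replacing $\mu$ by $e^g\mu$
replaces $\theta$ by $\theta+dd^cg$ and $u$ by $u-g$. In view of (ii), the
current $\theta_u$ therefore depends only on the complex manifold $X$. It is
the K\"ahler-Einstein current of \cite{BEGZ} when $K_X$ is big. In general it
is a counterpart of the canonical current of \cite{ST} whose construction
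requires no sections of powers of $K_X$.

\smallskip

The proof of Corollary~\ref{collapse} works for every nef class that satisfies
\eqref{noloss}. We do not prove convergence of $\omega_\ep$ for all nef classes
when $n\geq3$. If the currents with minimal singularities lose mass, then
Theorem~\ref{main} still holds, but the solutions to \eqref{approx} are
singular and differ from Yau's. It would be interesting to know whether the
lost mass, which for analytic singularities is described by the currents
$M_j^u$ of \cite{ABW}, enters the limit equation in that case.

\end{document}
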